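\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cf}{cf}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}

\title{Strong Chains of Arbitrary Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming $\mathrm{CH}$, we force chains of any prescribed length in ${}^{\omega_1}\omega_1$ and in $[\omega_1]^{\omega_1}$, strictly increasing modulo finite, without collapsing cardinals. Assuming $\mathrm{GCH}$, the chain can be replaced by any well-founded partial order in the case of functions, and by any partial order or Boolean algebra in the case of sets. The same holds on $\theta^+$ modulo sets of size ${<}\theta$, for every regular $\theta$. This improves results of Koszmider and of Asper\'o--Gallart.
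\end{abstract}

\maketitle

\section{Introduction}

Forcing gives us a great deal of control over the order of eventual domination. By a theorem of Hechler \cite{He}, any partial order embeds into ${}^\omega\omega$ modulo finite in some c.c.c.\ extension. Cummings and Shelah \cite{CS} proved a counterpart for ${}^\kappa\kappa$ modulo bounded sets, where $\kappa$ is regular and uncountable. Far less is known for smaller ideals, the first example being the ideal of finite subsets of $\omega_1$. We begin with the relevant notions and the known results.

\begin{definition}\label{def-strong}
Let $\theta$ be an infinite cardinal and let $(P,\preceq)$ be a partial order.
\begin{enumerate}[label=(\arabic*)]
\item A \emph{strong $P$-system of subsets of $\theta^+$} is a family $\langle X_x:x\in P\rangle$ of subsets of $\theta^+$ such that $|X_x\setminus X_y|<\theta$ if $x\preceq y$, and $|X_x\setminus X_y|=\theta^+$ if $x\not\preceq y$.
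\item A \emph{strong $P$-system of functions on $\theta^+$} is a family $\langle f_x:x\in P\rangle$ of functions from $\theta^+$ to $\theta^+$ such that $|\{\nu:f_x(\nu)\geq f_y(\nu)\}|<\theta$ if $x\prec y$, and $|\{\nu:f_x(\nu)>f_y(\nu)\}|=\theta^+$ if $x\not\preceq y$.
\item A \emph{strong embedding} of a Boolean algebra into $\mathcal P(\theta^+)/[\theta^+]^{<\theta}$ is a homomorphism that sends each non-zero element to the class of a set of size $\theta^+$.
\end{enumerate}
When $P$ is an ordinal $\lambda$, we speak of \emph{strong $\lambda$-chains}.
\end{definition}

Baumgartner \cite{Ba} showed that, over a model of $\mathrm{GCH}$, a cardinal-preserving forcing adds as many uncountable subsets of $\omega_1$ with pairwise finite intersections as one wishes. Chains turned out to be harder. Hajnal and Szentmikl\'ossy asked whether length $\omega_2$ is possible, and Koszmider showed that it is.

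\begin{theorem}[Koszmider, \cite{Ko1,Ko2}]
Under $\square_{\omega_1}$, a c.c.c.\ forcing adds a strong $\omega_2$-chain of subsets of $\omega_1$. Under $\mathrm{CH}$, a cardinal-preserving forcing adds a strong $\omega_2$-chain of functions on $\omega_1$.
\end{theorem}

Veli\v{c}kovi\'c and Venturi \cite{VV} gave another construction of the chain of functions, using Neeman's side conditions of two types. With a symmetric form of these side conditions, Asper\'o and Gallart went one cardinal further for sets.

\begin{theorem}[Asper\'o--Gallart, \cite{AG}]
Under $\mathrm{GCH}$, a cardinal-preserving forcing adds a strong $\omega_3$-chain of subsets of $\omega_1$.
\end{theorem}

They leave open the case of functions, and they point out that their argument breaks down at $\omega_4$. In the opposite direction, the domain $\theta^+$ cannot be enlarged. There is no chain of length $\theta^{+++}$ on $\theta^{++}$ modulo sets of size ${<}\theta$, either of functions (Shelah \cite{Sh}) or of sets (Inamdar \cite{In}). This leaves the following problem.

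\begin{question}\label{question}
How long can strong chains of subsets of $\theta^+$, or of functions on $\theta^+$, be?
\end{question}

For $\theta=\omega$ this is asked in \cite{In} and \cite{AG}. For general $\theta$, Shelah \cite[Problem 3]{Sh} asks whether a chain of functions of length $\theta^{++}$ is consistent. We show that every length is possible.

\begin{theorem}\label{mainA}
Assume $\mathrm{CH}$ and let $\lambda$ be any ordinal. There is a proper $\aleph_2$-Knaster forcing that adds a strong $\lambda$-chain of functions on $\omega_1$ and a strong $\lambda$-chain of subsets of $\omega_1$.

More generally, if $\theta$ is regular, $\theta^{<\theta}=\theta$ and $2^\theta=\theta^+$, then there is a ${<}\theta$-directed closed, $\theta^{++}$-Knaster forcing that preserves all cofinalities and adds strong $\lambda$-chains of both kinds on $\theta^+$.
\end{theorem}

In fact, under the hypothesis of \cite{AG}, there is no restriction on the shape of the order either.

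\begin{theorem}\label{mainB}
Assume $\mathrm{GCH}$ and let $\theta$ be an infinite regular cardinal.
\begin{enumerate}[label=(\arabic*)]
\item For every Boolean algebra $B$, some cofinality-preserving forcing adds a strong embedding of $B$ into $\mathcal P(\theta^+)/[\theta^+]^{<\theta}$.
\item For every partial order $P$, some cofinality-preserving forcing adds a strong $P$-system of subsets of $\theta^+$.
\item For every well-founded partial order $P$, some cofinality-preserving forcing adds a strong $P$-system of functions on $\theta^+$.
\end{enumerate}
\end{theorem}

Well-foundedness is necessary in (3), since countably many sets of size ${<}\theta$ do not cover $\theta^+$. We can also prescribe where the chains stop.

\begin{corollary}\label{spectrum}
Assume $\mathrm{GCH}$ and let $\aleph_2\leq\lambda\leq\mu$ be regular cardinals. Each of the following holds in some cofinality-preserving extension in which $2^{\aleph_0}=\mu$.
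\begin{enumerate}[label=(\arabic*)]
\item There is a strong $\gamma$-chain of subsets of $\omega_1$ if and only if $\gamma<\lambda^+$.
\item There is a strong $\lambda$-chain, but no strong $\lambda^+$-chain, of functions on $\omega_1$.
\end{enumerate}
\end{corollary}

A strong chain $\langle X_\alpha:\alpha<\gamma\rangle$ of subsets of $\omega_1$ always has $\gamma<(2^{\aleph_0})^+$, because the sets $X_{\alpha+1}\setminus X_\alpha$ are distinguished by their first $\omega$ elements. So for $\lambda=\mu$, every length allowed by this bound occurs in the model for (1).

Our side conditions are symmetric systems of models of a single type, as in Todor\v{c}evi\'c \cite{To} and Asper\'o--Mota \cite{AM}. Two further ideas are borrowed. From \cite{Ko2} and \cite{VV} we take the demand that, above the height of a model, the functions indexed in that model be increasing and well spaced. From \cite{AG} we take the device of making demands only for a set of \emph{active} models, which is not closed under isomorphisms. The new ingredient is the working part. For $\theta=\omega$, a condition mentions finitely many coordinates $\nu$, but at each of them it decides $f_\alpha(\nu)$ for \emph{countably} many $\alpha$. We require the trace of this information on any active model above $\nu$ to be an element of that model. This replaces the property $M\cap N\cap\omega_3\in N$, which is what confines the proof in \cite{AG} to $\omega_3$.

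Jakob and Krueger \cite{JK1} have developed a different approach to adding large objects with countable side conditions. It rests on a principle $\mathrm{SC}$ which postulates a family of models with an intersection property of this kind, and which does not follow from $\mathrm{CH}$ (relative to a Mahlo cardinal) \cite{JK2}. We have not seen the full text of \cite{JK1}, so we cannot compare its applications with ours. We make no use of $\mathrm{SC}$.

Section \ref{sec-prelim} fixes the notation and contains what we need about elementary submodels. Section \ref{sec-sym} deals with symmetric systems. In Section \ref{sec-forcing} we define the forcing, prove that it preserves cofinalities, and derive the results stated above.

\section{Preliminaries}\label{sec-prelim}

For undefined notions see \cite{Ku} and \cite{Cu}. From now on $\theta$ is an infinite regular cardinal such that $\theta^{<\theta}=\theta$ and $2^\theta=\theta^+$, and $\kappa=\theta^+$. A set is \emph{small} if it has size ${<}\theta$. Thus for $\theta=\omega$ we are assuming $\mathrm{CH}$, and small means finite. We write $h[X]$ for the image of $X$ under $h$, and $h\res X$ for the restriction of $h$ to $X\cap\dom(h)$. Sums and products of ordinals are taken in the sense of ordinal arithmetic, and $\sup\emptyset=0$.

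We fix an infinite ordinal $\lambda$ and a structure $T$ on $\lambda$ of one of two kinds.
\begin{itemize}[leftmargin=3em]
\item[(W)] $T$ is a strict partial order $\prec$ on $\lambda$ such that $\alpha\prec\beta$ implies $\alpha<\beta$.
\item[(B)] $T$ is a Boolean algebra with universe $\lambda$.
\end{itemize}
Every infinite well-founded partial order is isomorphic to one as in (W): enumerate it level by level. For Theorem \ref{mainA}, $\prec$ is the usual order of $\lambda$.

\subsection{Elementary submodels}

Let $\chi>2^{|\lambda|},2^\kappa$ be regular, let $\lhd$ well-order $H(\chi)$, and let $\mathfrak H=(H(\chi);\in,\lhd,\theta,\lambda,T)$, where the last three items are constants. Let $\cS$ be the set of elementary submodels $N$ of $\mathfrak H$ such that $|N|=\theta$, $\theta\subseteq N$, and every small subset of $N$ belongs to $N$. Since $\theta^{<\theta}=\theta$, each element of $H(\chi)$ lies in a member of $\cS$. The \emph{height} of $N\in\cS$ is the ordinal $\delta_N=N\cap\kappa$.

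There is at most one isomorphism between two models $N,N'\in\cS$, and we denote it by $\Psi_{N,N'}$. We call $N$ and $N'$ \emph{twins} if $\Psi_{N,N'}$ exists and fixes $N\cap N'$ pointwise. The next lemma will often be used without comment.

\begin{lemma}\label{basic}
Let $N,N'\in\cS$.
\begin{enumerate}[label=(\arabic*)]
\item $\delta_N$ is closed under sums and products. If $x\in N$ and $|x|\leq\theta$, then $x\subseteq N$. If $M\in\cS\cap N$, then $\delta_M<\delta_N$.
\item If $F\in N$ is a set of at most $\theta$ ordinals, then $N$ contains every initial segment of $F$ and the supremum of every subset of $F$.
\item $N\cap N'\in\cS$.
\item Suppose that $\Psi=\Psi_{N,N'}$ exists. Then $\delta_N=\delta_{N'}$, $\Psi$ is the identity on $\delta_N$, and $\Psi(x)=\Psi[x]$ for all $x\in N$ of size at most $\theta$. If $M\in\cS\cap N$, then $\Psi(M)\in\cS$ and $\Psi\res M=\Psi_{M,\Psi(M)}$.
\end{enumerate}
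\end{lemma}

\begin{proof}
Item (1) follows from elementarity and $\theta\subseteq N$. For (2), the set of initial segments and the set of suprema both belong to $N$ and have size at most $\theta$. Item (3) holds because $\mathfrak H$ has definable Skolem functions. In (4), $\Psi$ maps $\delta_N$ onto $\delta_{N'}$ preserving the order, and $\Psi(x)=\Psi[x]$ by (1). Finally, $M$ is elementary in $N$, so $\Psi[M]$ is elementary in $N'$ and hence in $\mathfrak H$. The other requirements for membership in $\cS$ are first order over $\mathfrak H$.
\end{proof}

The rest of this section is not needed for Theorem \ref{mainA}. Consider the hypothesis
\begin{equation}\tag{$\dagger$}
\mu^\theta=\mu^+\text{ and }\square_\mu\text{ hold for every cardinal $\mu$ with }\theta=\cf(\mu)<\mu\leq\lambda.
\end{equation}
For singular $\mu$, we use $\square_\mu$ in the following standard form. There are clubs $C_\alpha\subseteq\alpha$ of order type ${<}\mu$, for limit $\alpha<\mu^+$, such that $C_\beta=C_\alpha\cap\beta$ whenever $\beta<\alpha$ is a limit point of $C_\alpha$. The array built in the next proof is a variant of a Jensen matrix. For related uses of squares see \cite{FM}, \cite[\S7.6]{Wa} and \cite{SS}.

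\begin{lemma}\label{amenable}
Assume $(\dagger)$. If $N,N'\in\cS$ are twins and $F\in N\cap[\lambda]^{\leq\theta}$, then $F\cap N'\in N$.
\end{lemma}

\begin{proof}
Let $R=N\cap N'$. Say that a model \emph{covers} $X$ if it has an element $Z\supseteq X$ of size at most $\theta$. We prove the following by induction on the cardinal $\mu\leq\lambda$.
\begin{quote}
If both $N$ and $N'$ cover $X$, and $X\subseteq Y$ for some $Y\in R$ of size $\mu$, then $R$ covers $X$.
\end{quote}
This suffices. Indeed, $F\cap N'$ is included in $F$, in $\Psi_{N,N'}(F)$ and in $\lambda\in R$. So it is included in some $Z\in R$ of size at most $\theta$. As $Z\subseteq N'$, we get $F\cap N'=F\cap Z\in N$.

There is nothing to prove if $\mu\leq\theta$, so let $\mu>\theta$. Using a bijection in $R$, we may assume that $Y=\mu$. By Lemma \ref{basic}(2), $\sup X\in R$. If $\sup X<\mu$, apply the induction hypothesis with $\sup X+1$ in place of $Y$. Otherwise $\cf(\mu)\leq\theta$, and we fix in $R$ an increasing sequence $\langle\mu_i:i<\cf(\mu)\rangle$ of cardinals above $\theta$ with limit $\mu$. If $\cf(\mu)<\theta$, then $R$ covers each $X\cap\mu_i$ by induction, and so it covers $X$, since it contains its small subsets.

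Suppose that $\cf(\mu)=\theta$. Fix in $R$ a $\square_\mu$-sequence as above and an enumeration $\langle x_\alpha:\alpha<\mu^+\rangle$ of $[\mu]^{\leq\theta}$. For $i<\theta$ and $\alpha<\mu^+$, let $A^i_0=\emptyset$, $A^i_{\alpha+1}=A^i_\alpha\cup x_\alpha$, and for limit $\alpha$,
\[
A^i_\alpha=\begin{cases}\bigcup_{\beta\in C_\alpha}A^i_\beta,&\text{if }|C_\alpha|\leq\mu_i,\\ \emptyset,&\text{otherwise.}\end{cases}
\]
This array belongs to $R$. By induction on $\alpha$, we have that $|A^i_\alpha|\leq\mu_i$, that $A^i_\alpha$ increases with $i$, and that if $\beta<\alpha$, then $A^i_\beta\subseteq A^i_\alpha$ for all large enough $i$. Hence the families $I_\alpha=\bigcup_{i<\theta}[A^i_\alpha]^{\leq\theta}$ increase with $\alpha$, and their union is $[\mu]^{\leq\theta}$. Moreover,
\begin{equation}\label{continuity}
I_\alpha=\bigcup_{\beta<\alpha}I_\beta\quad\text{whenever }\cf(\alpha)>\theta,
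\end{equation}
because a subset of $A^i_\alpha$ of size at most $\theta$ is then included in $A^i_\beta$ for some limit point $\beta<\alpha$ of $C_\alpha$.

Let $\alpha$ be least such that $X\in I_\alpha$. We claim that $\alpha\in N$. Fix $Z\in N\cap[\mu]^{\leq\theta}$ with $X\subseteq Z$. Since $Z\in I_\xi$ for some $\xi\in N$, the ordinal $\beta=\min((N\cap\mu^+)\setminus\alpha)$ exists. Suppose that $\alpha<\beta$. Then $N\cap\beta\subseteq\alpha$, and so $\cf(\beta)>\theta$. Choose $i$ with $X\subseteq A^i_\beta$. The set $Z\cap A^i_\beta$ belongs to $N\cap I_\beta$. By \eqref{continuity} and elementarity, it belongs to $I_\xi$ for some $\xi\in N\cap\beta$. Then $X\in I_\xi$ and $\xi<\alpha$, a contradiction.

In the same way $\alpha\in N'$. So for some $i$ we have $X\subseteq A^i_\alpha\in R$ and $|A^i_\alpha|<\mu$, and the induction hypothesis applies.
\end{proof}

\section{Symmetric systems and amalgamation lemmas}\label{sec-sym}

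For $\theta=\omega$, the following notion and its two amalgamation lemmas are well known (see \cite{To,AM}). We include proofs because we need them for every $\theta$. For $\cM\subseteq\cS$, let $\cM(\delta)$ be the set of members of $\cM$ of height $\delta$, and define $\cM({<}\delta)$ and $\cM({\geq}\delta)$ accordingly.

\begin{definition}
A \emph{symmetric system} is a small set $\cM\subseteq\cS$ such that for all $M,N,N'\in\cM$:
\begin{enumerate}[label=(S\arabic*),leftmargin=3.5em]
\item If $\delta_N=\delta_{N'}$, then $N$ and $N'$ are twins.
\item If $\delta_M<\delta_N$, then $M$ belongs to some member of $\cM(\delta_N)$.
\item If $M\in N$ and $\delta_N=\delta_{N'}$, then $\Psi_{N,N'}(M)\in\cM$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{level}
Let $\cM$ be a symmetric system, $N\in\cM$ and $\cE=\cM(\delta_N)$.
\begin{enumerate}[label=(\arabic*)]
\item $\pi=\bigcup_{Q\in\cE}\Psi_{Q,N}$ is a function from $\bigcup\cE$ to $N$, and it is the identity on $N$. We call it the \emph{projection to $N$}.
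\item If $K\in\cM$ and $\delta_K>\delta_N$, then $K\cap\bigcup\cE=\bigcup(\cE\cap K)$.
\item Let $h$ be a partial function from $\lambda$ to $\delta_N$ such that $\dom(h)\setminus\bigcup\cE$ is small and $h\res Q\in Q$ for all $Q\in\cE$. Then $h\res K\in K$ for all $K\in\cM({\geq}\delta_N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\Psi_{Q,N}=\Psi_{Q',N}\circ\Psi_{Q,Q'}$, and $\Psi_{Q,Q'}$ fixes $Q\cap Q'$ pointwise.

(2) Let $x\in K\cap Q$ with $Q\in\cE$, and take $K'\in\cM(\delta_K)$ with $Q\in K'$. Then $x=\Psi_{K',K}(x)\in\Psi_{K',K}(Q)\in\cE\cap K$. The other inclusion is clear.

(3) Let $\delta_K>\delta_N$. By (2), $h\res K$ is the union of a small subset of $K$ and of the sets $h\res Q$ for $Q\in\cE\cap K$. These are fewer than $\theta$ elements of $K$.
\end{proof}

\begin{lemma}\label{amal-inside}
Let $\cM$ and $\cW$ be symmetric systems and let $N\in\cM$ be such that $\cM\cap N\subseteq\cW\in N$. Then
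\[
\cU=\cM({\geq}\delta_N)\cup\bigcup\{\Psi_{N,Q}(\cW):Q\in\cM(\delta_N)\}
\]
is a symmetric system that includes $\cM\cup\cW$.
\end{lemma}

\begin{proof}
Let $\cE$ and $\pi$ be as in Lemma \ref{level}. For $Q\in\cE$, the set $\cW_Q=\Psi_{N,Q}(\cW)$ is a symmetric system, by elementarity and Lemma \ref{basic}(4). We have $\cU({<}\delta_N)=\pi^{-1}[\cW]$, and so $\cU\cap Q=\cW_Q$. By (S2) and (S3), $\pi$ maps $\cM({<}\delta_N)$ into $\cM\cap N$. Hence $\cM\cup\cW\subseteq\cU$. Clause (S2) for $\cU$ follows from (S2) for $\cM$ and for the systems $\cW_Q$.

Let $M_0\in\cW_{Q_0}$ and $M_1\in\cW_{Q_1}$ have the same height, and put $M'=\Psi_{Q_0,Q_1}(M_0)\in\cW_{Q_1}$. Then
\[
\Psi_{M_0,M_1}=\Psi_{M',M_1}\circ(\Psi_{Q_0,Q_1}\res M_0).
\]
An element of $M_0\cap M_1$ is fixed by $\Psi_{Q_0,Q_1}$. So it lies in $M'\cap M_1$ and is fixed by $\Psi_{M',M_1}$ too. This gives (S1). Both factors send members of $\cU$ to members of $\cU$, which gives (S3) for the pair $M_0,M_1$.

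It remains to check (S3) for $K,K'\in\cM({\geq}\delta_N)$ of the same height and $M\in\cU({<}\delta_N)\cap K$. If $K\in\cE$, then $\Psi_{K,K'}(M)\in\cW_{K'}$. Otherwise, Lemma \ref{level}(2) gives $Q\in\cE\cap K$ with $M\in Q$. Then $Q'=\Psi_{K,K'}(Q)\in\cE$ and $\Psi_{K,K'}(M)=\Psi_{Q,Q'}(M)\in\cW_{Q'}$.
\end{proof}

\begin{lemma}\label{amal-twins}
If $Q,Q'\in\cS$ are twins and $\cW\in Q$ is a symmetric system, then so is $\cW\cup\Psi_{Q,Q'}(\cW)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{amal-inside} with $\cM=\{Q,Q'\}$ and discard the top level.
\end{proof}

\section{The forcing construction}\label{sec-forcing}

Until Subsection \ref{sec-conclusion} we assume that \emph{either $T$ is the usual order of $\lambda$, or $(\dagger)$ holds}. This assumption is used only in Lemma \ref{extension}.

A \emph{column} is a partial function from $\lambda$ to $\kappa$ of size at most $\theta$. One should think of it as a piece of the map $\alpha\mapsto f_\alpha(\nu)$, for a fixed $\nu$. Before defining the forcing, we prove two lemmas about extending columns.

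\begin{definition}\label{def-good}
Let $0<\eta<\kappa$. A column $h$ is \emph{$\eta$-good on $Y$} if $Y\subseteq\dom(h)$ and
\begin{itemize}
\item in case (W), $\sup\{h(\alpha):\alpha\in Y,\ \alpha\prec\beta\}+\eta\leq h(\beta)$ for all $\beta\in Y$;
\item in case (B), $h\res Y$ extends to a homomorphism from $T$ to $\{0,1\}$.
\end{itemize}
We use the first clause also for ordinal-valued functions on other partial orders.
\end{definition}

Goodness depends only on $h\res Y$, and it persists when we shrink $Y$ or $\eta$. If $N,Q\in\cS$ are isomorphic, $Y\subseteq N\cap\lambda$, and $h$ is $\eta$-good on $\Psi_{N,Q}[Y]$, then $h\circ\Psi_{N,Q}$ is $\eta$-good on $Y$, whether or not $h\in Q$. In case (B), the reason is that a $\{0,1\}$-valued function is good exactly when certain finite meets of elements of its domain and their complements are non-zero.

\begin{lemma}\label{filling}
Let $(W,\prec)$ be a strict partial order, let $F\subseteq W$, and let $g$ be an ordinal-valued function with domain $F$ which is $\delta$-good on $F$. Let $t:W\to\rho$, where $\eta\cdot\rho\leq\delta$ and $\eta>0$. Then $g$ extends to a function $e$ on $W$, with values at most $\sup\ran(g)+\delta$, which is $\eta$-good on every $Y\subseteq W$ on which $t$ is strictly increasing.
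\end{lemma}

\begin{proof}
Let $s(y)=\sup\{g(x):x\in F,\ x\prec y\}$, and for $y\notin F$ put $e(y)=s(y)+\eta\cdot(t(y)+1)$. Since $g$ is $\delta$-good, we have
\[
e(y)\geq s(y)+\eta\cdot t(y)+\eta\qquad\text{for all }y\in W.
\]
So it is enough to see that $e(x)\leq s(y)+\eta\cdot t(y)$ for all $x\prec y$ in $Y$. If $x\in F$, then $e(x)\leq s(y)$. If $x\notin F$, use $s(x)\leq s(y)$ and $t(x)+1\leq t(y)$.
\end{proof}

\begin{lemma}\label{extension}
Let $\cM$ be a symmetric system, $N\in\cM$, $\cE=\cM(\delta_N)$, and let $a\subseteq\lambda$ be small. Suppose that $M\in\cS\cap N$, $0<\eta<\delta_M$, $F\in M\cap[\lambda]^{\leq\theta}$, and that $g\in N$ is a column with domain $F$ which is $\delta_M$-good on $F$. Put $F_Q=\Psi_{N,Q}(F)$ for $Q\in\cE$, and $U=\bigcup_{Q\in\cE}F_Q$. Then $g$ extends to a function $e:U\cup a\to\delta_N$ such that
\begin{enumerate}[label=(\arabic*)]
\item $e$ is $\eta$-good on $a$ and on each $F_Q$, and
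\item $e\res Q\in Q$ for each $Q\in\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be the projection to $N$. Then $U=\pi^{-1}[F]$, so $U\cap Q=F_Q$. As $a$ is small and the values of $e$ will be below $\delta_N$, for (2) it is enough to have $e\res F_Q\in Q$.

In case (W) we need an auxiliary function. Let $\zeta=\otp(F)+1$ and $\rho=\zeta\cdot\theta$. These ordinals are in $M$, so $\eta\cdot\rho<\delta_M$. Define $t:U\cup a\to\rho$ by
\[
t(\alpha)=\begin{cases}\zeta\cdot\otp(a\cap\alpha)+\otp(F\cap\pi(\alpha)),&\text{if }\alpha\in U,\\ \zeta\cdot\otp(a\cap\alpha),&\text{if }\alpha\in a\setminus U.\end{cases}
\]
For $\alpha\in F_Q$ we have $\otp(F\cap\pi(\alpha))=\otp(F_Q\cap\alpha)$. Hence $t$ is strictly increasing on $a$ and on each $F_Q$, with respect to $<$ and therefore with respect to $\prec$.

Moreover, $t\res F_Q\in Q$. To see this, let $\langle\alpha_i:i<\tau\rangle$ enumerate $a$ increasingly and let $J_i=F_Q\cap(\alpha_i+1)$. By Lemma \ref{basic}(2) and since $\tau<\theta$, the sequence $\langle J_i:i<\tau\rangle$ is in $Q$. For $\alpha\in F_Q$, the ordinal $\otp(a\cap\alpha)$ equals $\{i<\tau:\alpha\notin J_i\}$. So $t\res F_Q$ is definable from parameters in $Q$.

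\smallskip
\textbf{Case 1.} Suppose that $T$ is the usual order. The function $g\circ(t\res F)^{-1}$ belongs to $N$ and is $\delta_M$-good on the subset $t[F]$ of $(\rho,<)$. By Lemma \ref{filling}, applied to $(\rho,<)$ and the identity map, it extends to some $\varphi:\rho\to\kappa$ which is $\eta$-good on $\rho$. We may choose $\varphi\in N$. Then $\varphi\subseteq\delta_N\times\delta_N$, so $\varphi=\Psi_{N,Q}(\varphi)\in Q$ for all $Q\in\cE$. Therefore $e=\varphi\circ t$ is as required.

\smallskip
\textbf{Case 2.} Suppose that $(\dagger)$ holds. There is an extension $e^*:U\cup a\to\delta_N$ of $g$ that satisfies (1). In case (W), it is given by Lemma \ref{filling} for $(U\cup a,\prec)$ and $t$. In case (B), we restrict a homomorphism that extends $g$. We now modify $e^*$ to get (2).

Enumerate $\cE$ as $\langle Q_i:i<\sigma\rangle$, with $\sigma<\theta$ and $Q_0=N$, and write $\Psi_i=\Psi_{N,Q_i}$. By Lemma \ref{amenable}, $F_{Q_i}\cap Q_j\in Q_i$, and hence
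\[
F_{ij}:=\{\alpha\in F:\Psi_i(\alpha)=\Psi_j(\alpha)\}=\Psi_i^{-1}(F_{Q_i}\cap Q_j)\in N.
\]
Let $e^*_i=e^*\circ(\Psi_i\res F)$, and let $c_i$ be its restriction to $\{\alpha\in F:\Psi_i(\alpha)\in a\}$. Each $c_i$ is a small subset of $N$. Thus $\langle c_i:i<\sigma\rangle$ and $\langle F_{ij}:i,j<\sigma\rangle$ belong to $N$. Consider the following statement, whose parameters are in $N$.
\begin{quote}
There is a sequence $\langle e_i:i<\sigma\rangle$ of functions from $F$ to $\kappa$, each $\eta$-good on $F$, such that $e_0=g$, $c_i\subseteq e_i$, and $e_i\res F_{ij}=e_j\res F_{ij}$ for all $i,j<\sigma$.
\end{quote}
It is true, as witnessed by the functions $e^*_i$. Choose a witness in $N$, and let
\[
e=(e^*\res a)\cup\bigcup_{i<\sigma}\Psi_i(e_i).
\]
If $\Psi_i(\alpha)=\Psi_j(\beta)$ with $\alpha,\beta\in F$, then applying $\pi$ gives $\alpha=\beta\in F_{ij}$. So the functions $\Psi_i(e_i)$ agree with each other. They agree with $e^*\res a$ because $c_i\subseteq e_i$. Hence $e$ is a function into $\delta_N$ that extends $g$ and satisfies (1), and $e\res F_{Q_i}=\Psi_i(e_i)\in Q_i$.
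\end{proof}

We can now define the forcing $\PP$. A condition is a tuple $p=(\cM_p,\cA_p,a_p,d_p,h_p)$ with the following properties.
\begin{enumerate}[label=(C\arabic*),leftmargin=3.5em]
\item $\cM_p$ is a symmetric system and $\cA_p\subseteq\cM_p$.
\item $a_p\subseteq\lambda$ and $d_p\subseteq\kappa$ are small.
\item $h_p=\langle h^\nu_p:\nu\in d_p\rangle$ is a sequence of columns.
\item If $N\in\cA_p$, $\nu\in d_p$ and $\nu<\delta_N$, then $h^\nu_p\res N\in N$.
\item If $N\in\cA_p$, $\nu\in d_p$ and $\nu\geq\delta_N$, then $h^\nu_p$ is $\delta_N$-good on $N\cap\lambda$.
\end{enumerate}
We let $q\leq p$ if
\begin{enumerate}[label=(O\arabic*),leftmargin=3.5em]
\item $\cM_q\supseteq\cM_p$, $\cA_q\supseteq\cA_p$, $a_q\supseteq a_p$ and $d_q\supseteq d_p$;
\item $h^\nu_q\supseteq h^\nu_p$ for all $\nu\in d_p$;
\item $h^\nu_q$ is $1$-good on $a_p$ for all $\nu\in d_q\setminus d_p$.
\end{enumerate}
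This relation is transitive, and $\PP\subseteq H(\chi)$.

The members of $\cA_p$ are the \emph{active} models. In case (W), clause (O3) promises that for $\alpha\prec\beta$ in $a_p$, the inequality $f_\alpha(\nu)<f_\beta(\nu)$ can fail only for $\nu\in d_p$. Clause (C4) lets an active model see everything that $p$ says about its own indices at its own coordinates, including the effect of smaller models that it does not contain. The gaps demanded by (C5) leave room for the values that must be inserted when two conditions are amalgamated.

\subsection{Density lemmas and basic properties of the forcing}

\begin{lemma}\label{closed}
$\PP$ is ${<}\theta$-directed closed.
\end{lemma}

\begin{proof}
Let $\Gamma\subseteq\PP$ be small and directed. Form $r$ by taking unions in the first four components, and the union of the columns at each $\nu$. A small directed union of symmetric systems is a symmetric system. If $N\in\cA_r$ and $\nu\in d_r$, then by directedness $h^\nu_r$ is the union of the $h^\nu_p$ for those $p\in\Gamma$ with $N\in\cA_p$ and $\nu\in d_p$. This gives (C5), and it gives (C4) because $N$ contains its small subsets. If $p\in\Gamma$ and $\nu\in d_r\setminus d_p$, then $\nu\in d_q$ for some $q\leq p$ in $\Gamma$, so $h^\nu_r$ is $1$-good on $a_p$. Thus $r$ is a lower bound of $\Gamma$.
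\end{proof}

\begin{lemma}\label{dens1}
For all $p\in\PP$ and $\alpha<\lambda$ there is $q\leq p$ such that $\alpha\in a_q$ and $\alpha\in\dom(h^\nu_q)$ for all $\nu\in d_p$.
\end{lemma}

\begin{proof}
Add $\alpha$ to $a_p$, and add the pair $(\alpha,0)$ to each column that is undefined at $\alpha$. Adding one such pair does not affect (C4) or (C5).
\end{proof}

\begin{lemma}\label{dens2}
Let $p\in\PP$, $\nu_0<\kappa$ and $\alpha,\beta<\lambda$. In case (W) assume that $\beta\not\preceq\alpha$, and in case (B) that $\beta$ is not the zero of $T$. Then there are $q\leq p$ and $\nu\in d_q$ above $\nu_0$ such that $h^\nu_q(\alpha)<\nu\leq h^\nu_q(\beta)$ in case (W), and $h^\nu_q(\beta)=1$ in case (B).
\end{lemma}

\begin{proof}
Let $Y=a_p\cup\{\alpha,\beta\}\cup(\lambda\cap\bigcup\cA_p)$ and $\eta=\sup\{\delta_N:N\in\cA_p\}+1$. Choose $\nu\in\kappa\setminus d_p$ above $\nu_0$ and $\eta\cdot\otp(Y)$. In case (W), define $h$ on $Y$ by
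\[
h(\gamma)=\begin{cases}\nu+\eta\cdot(\otp(Y\cap\gamma)+1),&\text{if }\beta\preceq\gamma,\\ \eta\cdot(\otp(Y\cap\gamma)+1),&\text{otherwise.}\end{cases}
\]
In case (B), let $h$ be the restriction to $Y$ of a homomorphism sending $\beta$ to $1$. In both cases $h$ is $\eta$-good on $Y$. We get $q$ by adding $\nu$ to $d_p$, with column $h$.
\end{proof}

\begin{lemma}\label{ontop}
If $N\in\cS$ and $p\in\PP\cap N$, then there is $q\leq p$ with $N\in\cA_q$.
\end{lemma}

\begin{proof}
Add $N$ to $\cM_p$ and to $\cA_p$. As $\cM_p\subseteq N$, we still have a symmetric system. For each $\nu\in d_p$ we have $\nu<\delta_N$ and $h^\nu_p\res N=h^\nu_p\in N$.
\end{proof}

For $p\in\PP$ and $N\in\cA_p$, the \emph{restriction of $p$ to $N$} is the tuple
\[
p\res N=\big(\cM_p\cap N,\ \cA_p\cap N,\ a_p\cap N,\ d_p\cap N,\ \langle h^\nu_p\res N:\nu\in d_p\cap N\rangle\big).
\]
By (C4), each of its components is a small subset of $N$. Hence $p\res N\in N$.

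\subsection{Properness}

\begin{definition}
Let $p\in\PP$ and $N\in\cA_p$. A condition $q$ is an \emph{$N$-reflection of $p$} if $q\res M=p\res N$ for some $M\in\cA_q$.
\end{definition}

\begin{lemma}\label{amalgamation}
Let $p\in\PP$ and $N\in\cA_p$. If $q\in\PP\cap N$ is an $N$-reflection of $p$, then $p$ and $q$ are compatible.
\end{lemma}

\begin{proof}
Fix $M\in\cA_q$ with $q\res M=p\res N$. Then $p\res N\in M\in N$. Let $\cE=\cM_p(\delta_N)$ and let $\pi$ be the projection to $N$. Put
\[
F=(a_p\cap N)\cup\Big(\lambda\cap\bigcup(\cM_p\cap N)\Big),\qquad\eta=\sup\{\delta_K:K\in\cM_p\cap N\}+1.
\]
Both are definable from $p\res N$. So $F\in M$, $F\subseteq M$ and $\eta<\delta_M$. Let $F_Q$ and $U=\pi^{-1}[F]$ be as in Lemma \ref{extension}. Call $K\in\cA_p$ \emph{low} if $\delta_K<\delta_N$, and \emph{high} otherwise. We will use two observations.
\begin{enumerate}[label=(\roman*)]
\item If $K$ is low, then $\delta_K<\eta$ and $K\cap\lambda\subseteq F_Q$ for some $Q\in\cE$. Indeed, $K$ belongs to some $Q\in\cE$, and $\Psi_{Q,N}(K)\in\cM_p\cap N$.
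\item If $k\in N$ is a column, then $k\circ\pi$ is a column, and $(k\circ\pi)\res K\in K$ for every high $K$. This follows from Lemma \ref{level}(3), as $(k\circ\pi)\res Q=\Psi_{N,Q}(k)\in Q$ for all $Q\in\cE$.
\end{enumerate}

We define a common extension $r$. Since $\cM_p\cap N\subseteq\cM_q\in N$, Lemma \ref{amal-inside} gives a symmetric system $\cM_r\supseteq\cM_p\cup\cM_q$. Let $\cA_r=\cA_p\cup\cA_q$, $a_r=a_p\cup a_q$ and $d_r=d_p\cup d_q$. Note that
\[
d_p\cap d_q=d_p\cap N=d_q\cap M.
\]
For each $\nu\in d_r$ we now define $h^\nu_r$ and verify (C4), (C5), (O2) and (O3) at $\nu$. Recall that, for a given model $K$, clauses (C4) and (C5) depend only on $h^\nu_r\res K$.

\smallskip
\textbf{Case 1.} Suppose that $\nu\in d_p\setminus d_q$, so that $\nu\geq\delta_N$. Let $h^\nu_r=h^\nu_p$. The requirements coming from $p$ are met. The column $h^\nu_p$ is $\delta_N$-good on $N\cap\lambda$. Hence it is $1$-good on $a_q$, and it is $\delta_K$-good on $K\cap\lambda$ for each $K\in\cA_q$. These are the requirements coming from $q$.

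\smallskip
\textbf{Case 2.} Suppose that $\nu\in d_p\cap d_q$, so that $\nu<\delta_M$ and $h^\nu_p\res N=h^\nu_q\res M$. Let $k=h^\nu_q\res(\lambda\setminus M)\in N$, and put
\[
h^\nu_r=h^\nu_p\cup\big((k\circ\pi)\res(\lambda\setminus\dom(h^\nu_p))\big).
\]
Then $h^\nu_r\supseteq h^\nu_p$ and $h^\nu_r\res N=h^\nu_q$. This gives (O2), as well as (C4) and (C5) for the models in $\cA_q$. If $K$ is low, then $\pi[K\cap\lambda]\subseteq F\subseteq M$ by (i). So $K$ is disjoint from $\dom(k\circ\pi)$, and $h^\nu_r\res K=h^\nu_p\res K$. If $K$ is high, then $\nu<\delta_K$. Both $h^\nu_p\res K$ and $(k\circ\pi)\res K$ belong to $K$, by (C4) for $p$ and by (ii). Hence $h^\nu_r\res K\in K$.

\smallskip
\textbf{Case 3.} Suppose that $\nu\in d_q\setminus d_p$, so that $\delta_M\leq\nu<\delta_N$. By (C5) for $q$ and $M$, the column $g=h^\nu_q\res F\in N$ is $\delta_M$-good on $F$. Let $e:U\cup a_p\to\delta_N$ be given by Lemma \ref{extension} with $a=a_p$, and put
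\[
h^\nu_r=e\cup\big((h^\nu_q\circ\pi)\res(\lambda\setminus\dom(e))\big).
\]
Since $\dom(e)\cap N=F$ and $e\supseteq g$, we have $h^\nu_r\res N=h^\nu_q$. So the requirements coming from $q$ are met. Clause (O3) for $p$ holds because $e$ is $\eta$-good on $a_p$. If $K$ is low, then $\delta_K<\nu$, and $e$ is $\delta_K$-good on $K\cap\lambda$ by (i). If $K$ is high, then $\nu<\delta_K$. We have $e\res K\in K$ by Lemma \ref{level}(3), and $(h^\nu_q\circ\pi)\res K\in K$ by (ii). Hence $h^\nu_r\res K\in K$.

\smallskip
Therefore $r$ is a condition, and it extends both $p$ and $q$.
\end{proof}

\begin{lemma}\label{proper}
$\PP$ preserves the regularity of $\kappa$. If $\theta=\omega$, then $\PP$ is proper.
\end{lemma}

\begin{proof}
Let $\chi^*$ be a large regular cardinal. Let $N^*$ be an elementary submodel of $H(\chi^*)$ of size $\theta$ that contains its small subsets and includes $\theta\cup\{\mathfrak H,\PP\}$. Then $N=N^*\cap H(\chi)\in\cS$. By Lemma \ref{ontop}, each condition in $N^*$ has an extension $p_0$ with $N\in\cA_{p_0}$.

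We show that $p_0$ is $(N^*,\PP)$-generic. Let $D\in N^*$ be dense and let $p\leq p_0$. We may assume that $p\in D$. The statement
\[
\exists q\in D\ \exists M\in\cA_q\ (q\res M=x)
\]
holds for the parameter $x=p\res N\in N^*$, as witnessed by $p$ and $N$. By elementarity, $D\cap N^*$ contains an $N$-reflection $q$ of $p$. Then $q\in N$, and $q$ is compatible with $p$ by Lemma \ref{amalgamation}.

This proves properness when $\theta=\omega$. In general, any condition and any name for a function from $\theta$ to $\kappa$ belong to some such $N^*$, and then $p_0$ forces the range of the function to be included in $\delta_N$.
\end{proof}

\subsection{The chain condition}

\begin{lemma}\label{cc}
$\PP$ has the $\kappa^+$-Knaster condition.
\end{lemma}

\begin{proof}
Given conditions $p_\xi$ for $\xi<\kappa^+$, choose $Q_\xi\in\cS$ with $p_\xi\in Q_\xi$. As $\kappa^\theta=\kappa$, we may assume that the $Q_\xi$ form a $\Delta$-system with root $R$. Expand each $Q_\xi$ by constants for $p_\xi$ and for the elements of $R$. There are at most $2^\theta=\kappa$ isomorphism types of such structures, so we may assume that they are all isomorphic.

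Let $p,q$ be two of the remaining conditions, and let $Q,Q'$ be the corresponding models. These are twins, and $\Psi=\Psi_{Q,Q'}$ sends $p$ to $q$. So $d_p=d_q$, and $h^\nu_q=\Psi(h^\nu_p)$ for all $\nu\in d_p$. Since $\Psi$ fixes $R$ and $\delta_Q$ pointwise, $h^\nu_p\res R=h^\nu_q\res R$. Therefore $h^\nu_r=h^\nu_p\cup h^\nu_q$ is a column with $h^\nu_r\res Q=h^\nu_p$ and $h^\nu_r\res Q'=h^\nu_q$. Let
\[
r=(\cM_p\cup\cM_q,\ \cA_p\cup\cA_q,\ a_p\cup a_q,\ d_p,\ \langle h^\nu_r:\nu\in d_p\rangle).
\]
Clause (C1) holds by Lemma \ref{amal-twins}. Clauses (C4) and (C5) are inherited from $p$ and $q$, because the members of $\cA_p$ are subsets of $Q$ and those of $\cA_q$ are subsets of $Q'$. As (O3) is vacuous, $r$ extends $p$ and $q$.
\end{proof}

\subsection{Conclusion}\label{sec-conclusion}

\begin{theorem}\label{general}
Suppose that $T$ is the usual order of $\lambda$, or that $(\dagger)$ holds. Then $\PP$ is ${<}\theta$-directed closed and $\kappa^+$-Knaster, preserves all cofinalities, and is proper if $\theta=\omega$. In case (W) it adds a strong $T$-system of functions on $\kappa$ and a strong $T$-system of subsets of $\kappa$. In case (B) it adds a strong embedding of $T$ into $\mathcal P(\kappa)/[\kappa]^{<\theta}$.
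\end{theorem}

\begin{proof}
The preservation properties follow from Lemmas \ref{closed}, \ref{proper} and \ref{cc}. Let $G$ be generic, let $d=\bigcup_{p\in G}d_p$, and for $\nu\in d$ let $h^\nu=\bigcup\{h^\nu_p:p\in G,\ \nu\in d_p\}$. By Lemma \ref{dens1}, each $h^\nu$ is a total function from $\lambda$ to $\kappa$. By Lemma \ref{dens2}, $d$ is unbounded in $\kappa$. So $|d|=\kappa$, and it is enough to produce functions with domain $d$ and subsets of $d$.

If $a\subseteq\lambda$ is finite, then $a\subseteq a_p$ for some $p\in G$. Every $\nu\in d\setminus d_p$ belongs to $d_q$ for some $q\leq p$ in $G$. Hence, by (O3),
\begin{equation}\label{almost}
\{\nu\in d:h^\nu\text{ is not $1$-good on }a\}\text{ is small.}
\end{equation}

In case (W), let $f_\alpha(\nu)=h^\nu(\alpha)$ and $X_\alpha=\{\nu\in d:f_\alpha(\nu)\geq\nu\}$. If $\alpha\prec\beta$, then by \eqref{almost} we have $f_\alpha(\nu)<f_\beta(\nu)$ outside a small set, and this small set includes $X_\alpha\setminus X_\beta$. If $\beta\not\preceq\alpha$, then by Lemma \ref{dens2} there are $\kappa$ many $\nu$ with $f_\alpha(\nu)<\nu\leq f_\beta(\nu)$, and all of them lie in $X_\beta\setminus X_\alpha$.

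In case (B), let $X_\alpha=\{\nu\in d:h^\nu(\alpha)=1\}$. Applying \eqref{almost} to the finite subalgebras of $T$, we see that $\alpha\mapsto X_\alpha$ is a homomorphism modulo small sets. By Lemma \ref{dens2}, $|X_\beta|=\kappa$ unless $\beta$ is the zero of $T$.
\end{proof}

Theorem \ref{mainA} is the special case in which $T$ is the usual order.

\begin{proof}[Proof of Theorem \ref{mainB}]
Item (2) follows from (1), since $x\mapsto\{z:z\preceq x\}$ embeds $P$ into the Boolean algebra $\mathcal P(P)$ of the ground model. For (1) and (3), we may enlarge the given structure to an infinite one and present it as a structure $T$ on an ordinal $\lambda$, as in (B) or (W). By Theorem \ref{general}, it suffices to force $(\dagger)$ while preserving cofinalities and adding no $\theta$-sequences of ordinals.

This is standard. Let $E$ be the set of singular cardinals $\mu\leq\lambda$ of cofinality $\theta$. For $\mu\in E$, Jensen's poset for adding a $\square_\mu$-sequence by initial segments has size $2^\mu=\mu^+$ and is $(\mu+1)$-strategically closed (see \cite[\S6]{CFM}). Force with the Easton-support product of these posets. For each regular $\rho$, the part of the product indexed by $E\cap\rho$ has size at most $\rho$, and the rest is $(\rho+1)$-strategically closed. By Easton's lemma, which holds for strategic closure (see \cite[\S5]{Cu}), every $\rho$-sequence of ordinals in the extension is added by the first part. Hence cofinalities are preserved, and no $\theta$-sequences of ordinals are added. So in the extension $\theta^{<\theta}=\theta$ and $2^\theta=\theta^+$, and both $\mu^\theta=\mu^+$ and $\square_\mu$ hold for all $\mu\in E$.
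\end{proof}

\begin{proof}[Proof of Corollary \ref{spectrum}]
Let $\theta=\omega$, and let $L$ be ${}^{<\omega}\lambda$ with the lexicographic order. Since $L$ contains an ordered sum of $\lambda$ copies of itself, an induction shows that every $\gamma<\lambda^+$ embeds into $L$. For (1), add a strong $L$-system of subsets of $\omega_1$ as in the proof of Theorem \ref{mainB}. The preliminary product adds no $\omega_1$-sequences of ordinals, so it preserves $\lambda^{\aleph_1}=\lambda$ and $\mu^{\aleph_1}=\mu$. For (2), add a strong $\lambda$-chain of functions by Theorem \ref{mainA}.

In both cases, the object added by $\PP$ is determined by $\lambda$ elements of the Boolean completion of $\PP$. By the $\aleph_2$-c.c., these generate a complete subalgebra of size at most $\lambda^{\aleph_1}=\lambda$. The corresponding intermediate model contains the object and has the same cofinalities. By counting names, it still satisfies $\lambda^{\aleph_1}=\lambda$ and $\mu^{\aleph_1}=\mu$. Force over it with $\operatorname{Fn}(\mu,2)$. The object survives, and $2^{\aleph_0}=\mu$.

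That there are no strong $\lambda^+$-chains follows from Kunen's isomorphism-of-names argument. Suppose that $s$ forces $\langle\dot x_\xi:\xi<\lambda^+\rangle$ to be a strong chain of either kind. We may take each $\dot x_\xi$ to be a nice $\operatorname{Fn}(S_\xi,2)$-name, where $\dom(s)\subseteq S_\xi\in[\mu]^{\aleph_1}$. As $\lambda^{\aleph_1}=\lambda$, the $\Delta$-system lemma and a count of types give $\xi<\xi'$ and a bijection from $S_\xi$ to $S_{\xi'}$ that fixes their intersection pointwise and carries $\dot x_\xi$ to $\dot x_{\xi'}$. It extends to an involution of $\mu$. The induced automorphism fixes $s$ and exchanges the two names. This is impossible, since the order of a strong chain is asymmetric.
\end{proof}

\begin{remark}
Question \ref{question} consistently has the same answer for some singular $\theta$. Suppose that $2^\theta=\theta^+$ and that $\theta$ is supercompact and remains so after any ${<}\theta$-directed closed forcing, as in \cite{La}. Apply Theorem \ref{mainA} and then Prikry forcing at $\theta$. Cardinals are preserved, so the strong $\lambda$-chains on $\theta^+$ survive, and $\theta$ becomes a strong limit cardinal of cofinality $\omega$.
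\end{remark}

\begin{remark}
For $\theta=\omega$ and $\lambda<\aleph_\omega$, the hypothesis $(\dagger)$ is vacuous. So for structures of size ${<}\aleph_\omega$, the conclusions of Theorem \ref{mainB} for $\omega_1$ follow from $\mathrm{CH}$ alone, by a proper $\aleph_2$-Knaster forcing. We do not know whether this is true for all Boolean algebras. Nor do we know whether arbitrarily long strong chains can be added, without collapsing cardinals, over every model of $\mathrm{ZFC}$.
\end{remark}

\end{document}
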